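\documentclass[11pt,leqno]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Lat{\mathcal{L}}
\def\T{\mathcal{T}}
\def\Ha{\mathcal{H}^1}
\def\eps{\varepsilon}
\def\dev{\operatorname{dev}}
\def\dist{\operatorname{dist}}
\def\dv{\operatorname{div}}
\def\res{\mathbin{\llcorner}}

\title{On the Wulff shape of planar Lennard-Jones and Morse clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this article, we determine the macroscopic shape of the ground states of $N$ particles in the plane whose pair potential has a narrow well and a tail of infinite range. The class contains the Lennard-Jones potentials $r^{-2p}-2r^{-p}$ with large $p$ and all sufficiently stiff Morse potentials. No reference lattice is assumed, so that elastic relaxation, dislocations and polycrystals all compete. We prove that the term of order $\sqrt N$ in the minimal energy has a limiting coefficient, and that the rescaled ground states converge, up to rigid motions, to a single crystal which fills the Wulff shape of the relaxed surface tension. The proof combines a first order $\Gamma$-convergence analysis with a Wulff inequality for polycrystals.
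\end{abstract}

\noindent\textbf{Key words.} Crystallization; Wulff shape; atomistic-to-continuum; $\Gamma$-convergence.

\noindent\textbf{AMS subject classifications.} 49J45, 49Q20, 74G65, 82B24, 82D25

\section{Introduction}

The crystallization problem concerns the minimizers of
\[
H(x_1,\dots,x_N)=\sum_{k<l}V(|x_k-x_l|)
\]
for large $N$. Its microscopic part asks whether the particles arrange themselves on a lattice. Its macroscopic part asks for the shape of the cluster, which is expected to be a single crystal bounded according to Wulff's construction. We refer to \cite{BL} for a survey of both questions.

In the plane, the macroscopic part is understood for the sticky and soft disc potentials of \cite{HR,Ra}, whose ground states are exact subsets of the triangular lattice. The limit shape is then a regular hexagon, see Au Yeung, Friesecke and Schmidt \cite{AFS}. For a smooth well with an attractive tail, the atoms near the surface are displaced and the combinatorial arguments of these works no longer apply. For such potentials with a narrow well, Theil \cite{Th06} proved $\min H=e_\infty N+O(\sqrt N)$, where $e_\infty$ is the energy per atom of the triangular lattice. For soft potentials of short range it is shown in \cite{AFS} that subsequences of rescaled ground states converge to some set of finite perimeter. To our knowledge, the limit shape has not been identified for any pair potential whose ground states are elastically relaxed.

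We solve this problem for a class of potentials with a narrow well and infinite range. Our main result, Theorem~\ref{th:main}, provides a convex body $W$ with hexagonal symmetry such that
\[
\inf H=e_\infty N+2\sqrt{|W|/\varrho}\,\sqrt N+o(\sqrt N),
\]
where $\varrho$ is the number density of the lattice. After rescaling and rigid motions, the ground states converge to a dilate of $W$, and their local lattice orientation converges to a constant. The set $W$ is the Wulff shape of a surface tension which accounts for all relaxations and reconstructions of the surface. By Proposition~\ref{prop:lj}, this applies to
\begin{equation}\label{def:lj}
V(r)=r^{-2p}-2r^{-p}\qquad\text{and}\qquad V(r)=e^{-2p(r-1)}-2e^{-p(r-1)}
\end{equation}
for all sufficiently large $p$.

Our approach carries over to the plane the scheme by which Sch\"affner and Schl\"omerkemper \cite{SS} locate the crack in a quasicontinuum model of a Lennard-Jones chain. Following \cite{BC,SSZ}, they subtract a tangent whose sum telescopes, and so write the excess energy as a sum of non-negative terms. They then derive the boundary layer energies of first order, and compare them to exclude unwanted interfaces without computing them. We use the telescoping twice. Applied to the energy, it removes the terms which are linear in the strain. Applied to the lattice orientation, it shows that the gradient of the orientation is a small divergence plus a remainder of the size of the energy. This gives compactness and an explicit price for grain boundaries. The comparison step becomes an isoperimetric inequality, Proposition~\ref{prop:wulff}: the price exceeds whatever a cluster can gain by turning parts of its surface into favourable directions.

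The article is organized as follows. Section~2 introduces the potentials and the orientation field. In Section~3 we rewrite the energy and recover its leading order. Section~4 contains the compactness result, the surface tension and the first order limit (Theorem~\ref{th:gamma}). In Section~5 we prove the main theorem, show that $W$ tends to the regular hexagon as the well shrinks, and check the hypotheses for \eqref{def:lj}.

Surface energies with elastic relaxation were studied for chains in \cite{BC,JKST,SSZ}, and for a planar mass-spring model with a given reference lattice in \cite{Th11}. Without a reference lattice, $\Gamma$-limits at the surface scaling were derived for sticky discs in \cite{DNP,FKS} and recently for general rigid interactions in \cite{KZ}. In these works every distortion of the lattice costs a fixed amount of energy. Compactness of orientations in the presence of elasticity is known for a semi-discrete dislocation model \cite{FGS,LL}, through rigidity estimates for incompatible fields. From \cite{Th06} we take the argument of Lemma~\ref{lem:sep} and the idea of expressing long bonds through short ones.

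Our threshold for $p$ is not explicit, and the classical value $p=6$ is not covered. Neither do we decide whether $W$ has exactly flat facets, nor treat three dimensions.

\section{Setting of the Problem}

We identify $\R^2$ with $\mathbb C$. The triangular lattice $\Lat=\Z+e^{i\pi/3}\Z$ has density $\varrho=2/\sqrt3$. For a small parameter $\alpha>0$ we consider potentials $V:[0,\infty)\to\R\cup\{+\infty\}$ which are of the form $V=V_0+V_1$ on $[1-\alpha,\infty)$ and satisfy the following hypotheses.
\begin{itemize}
\item[{[V1]}] (repulsion) $V\geq1/\alpha$ on $[0,1-\alpha)$.
\item[{[V2]}] (narrow well) $V_0=0$ on $[1+\alpha,\infty)$, and there is a constant $c_V<\infty$ such that
\[
\alpha^{-1}(r-1)^2\leq V_0(r)+1\leq c_V(r-1)^2\qquad\text{for }|r-1|\leq\alpha.
\]
\item[{[V3]}] (tail) $V_1\in C^2$, $\ |V_1(r)|+|V_1'(r)|+|V_1''(r)|\leq\alpha r^{-16}$, and $\sum_{\xi\in\Lat\setminus\{0\}}|\xi|V_1'(|\xi|)=0$.
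\end{itemize}
The last condition fixes the unit of length so that $\Lat$ is free of stress. Throughout, [V1]--[V3] are assumed with $\alpha\leq\alpha_0$, where $\alpha_0\leq1/20$ is a sufficiently small universal constant. The letter $C$ denotes universal constants. Constants $C_n$ may depend on $V$ and on the index $n$ introduced in Section~3.

A \emph{configuration} is a set $X\subset\R^2$ whose points, called atoms, have mutual distances at least $1-\alpha$. For finite $X$ we put
\[
e_\infty=\frac12\sum_{\xi\in\Lat\setminus\{0\}}V(|\xi|),\qquad E(X)=H(X)-e_\infty\#X,\qquad m(N)=\inf_{\#X=N}E(X).
\]

\begin{lemma}\label{lem:sep}
The infimum of $H$ over $(\R^2)^N$ equals $e_\infty N+m(N)$, and every minimizer is a configuration.
\end{lemma}

\begin{proof}
Let $k$ be the largest number of particles in an open disc of diameter $1-\alpha$, and suppose $k\geq2$. The particles in such a disc have mutual energy at least $k^2/(4\alpha)$. Since $V(r)\geq-C(1+r)^{-16}$, their interaction with the others is at least $-Ck^2$. Moving them far away from each other and from the rest therefore reduces the number of pairs at distance less than $1-\alpha$, and strictly lowers $H$ if $H$ is finite. Finitely many such steps lead to a configuration.
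\end{proof}

Two atoms are \emph{close} if their distance is at most $21/20$, and they form a \emph{bond} if it is less than $1+\alpha$. Two atoms close to $x$ subtend at $x$ an angle of at least $2\arcsin(19/42)>2\pi/7$. Hence at most six atoms are close to $x$. The segments joining close atoms do not cross, since a convex quadrilateral with sides at least $19/20$ has a diagonal of length at least $19\sqrt2/20$. We define
\begin{equation}\label{def:e0}
e_0(x)=e_0(x,X)=3+\frac12\sum_{y\in X\setminus\{x\}}V_0(|x-y|).
\end{equation}
If $x$ has $k$ bonds $b$, of lengths $|b|$, then [V2] gives
\begin{equation}\label{ineq:e0}
e_0(x)\geq\frac{6-k}2+\frac1{2\alpha}\sum_{b}(|b|-1)^2 .
\end{equation}

An atom with six bonds is called \emph{regular}. The angles between its consecutive bonds are at least $\pi/3-C\alpha$, and thus equal to $\pi/3+O(\alpha)$. Let $\T(X)$ be the set of all triangles spanned by two consecutive bonds of a regular atom. For a triangle $T$, let $s_T$ be the largest deviation of a side length from $1$. If $T\in\T(X)$, then $s_T\leq C\alpha$, so $T$ is a face of the planar graph of close pairs. A side is \emph{free} if it belongs to exactly one triangle of $\T(X)$.

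Let $T$ be any triangle with $s_T\leq C\alpha$. Choose an orientation preserving affine map from $T$ onto a unit triangle of $\Lat$, and write its linear part as
\begin{equation}\label{def:chart}
z\mapsto e^{a_T-i\theta_T}(z+\beta_T\bar z),\qquad a_T,\theta_T\in\R,\quad\beta_T\in\mathbb C,\quad |a_T|+|\beta_T|\leq Cs_T.
\end{equation}
Another choice multiplies this by a sixth root of unity. Thus $a_T$, $\beta_T$ and $u_T:=e^{6i\theta_T}$ depend only on $T$. The \emph{orientation field} $u_X:\R^2\to S^1\cup\{0\}$ equals $u_T$ on $T\in\T(X)$ and $0$ elsewhere. Given configurations $X_j$ and numbers $\eps_j\to0$, we always write $u_j(y)=u_{X_j}(y/\eps_j)$. We also set $E_0(X;A)=\sum_{x\in X\cap A}e_0(x)$ and $E_0(X)=E_0(X;\R^2)$.

\begin{lemma}\label{lem:tri}
(i) Every $T\in\T(X)$ satisfies $s_T^2\leq C\alpha E_0(X;T)$, where $T$ is taken closed.\\
(ii) An atom $x$ is an endpoint of at most $8e_0(x)$ free sides.\\
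(iii) If $\eps_j^2\#X_j$ and $\eps_jE_0(X_j)$ are bounded, then for all bounded Lipschitz functions $\zeta$
\[
\eps_j^2\sum_{x\in X_j}\zeta(\eps_jx)-\varrho\int\zeta|u_j|\,dy\to0.
\]
\end{lemma}

\begin{proof}
(i) For a side which is a bond we use \eqref{ineq:e0}. An endpoint of any other side has at most five bonds, hence $e_0\geq1/2$, while $s_T^2\leq C\alpha^2$.

(ii) No free side ends at a regular atom. Let $x$ be irregular. Each triangle at $x$ has a regular vertex $y$, and the side $xy$ is not free. So the triangles around $x$ come in maximal runs of at least two. A run involves at least three of the at most six sides at $x$, and different runs share no side. Hence there are at most two runs and at most four free sides, whereas $e_0(x)\geq1/2$.

(iii) We have $\varrho|T|=\frac12+O(s_T)$. Give one third of this amount to each vertex of $T$. A regular atom receives $1+O(\sum_{T\ni x}s_T)$. The number of irregular atoms is $O(\eps_j^{-1})$, and $\sum_Ts_T=O(\eps_j^{-3/2})$ by (i) and the Cauchy--Schwarz inequality.
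\end{proof}

For sets $X,Y,A\subset\R^2$, let $d_A(X,Y)$ be the larger of $\sup_{X\cap A}\dist(\cdot,Y)$ and $\sup_{Y\cap A}\dist(\cdot,X)$. The deviation from a perfect lattice around $x\in X$ is measured by
\[
\dev_R(x)=\min\Big\{1,\inf_{\theta\in\R}d_{B_R(x)}(X,x+e^{i\theta}\Lat)\Big\}.
\]

\begin{lemma}\label{lem:rigid}
For $R\geq1$ and $x\in X$ we have $\dev_R(x)^2\leq CR^4E_0(X;B_{2R+4}(x))$.
\end{lemma}

\begin{proof}
Denote the energy on the right by $s^2$. We may assume that $R^2s$ is small. Then all atoms in $B_{2R+4}(x)$ are regular, their bonds have length $1+O(s)$, and their mutual distances are at least $1-Cs$. Consequently the neighbours of each atom in $B_{2R+2}(x)$ form a regular unit hexagon up to an error $Cs$. Choose $\theta$ according to the hexagon at $x$.

Let $\xi\in\Lat$ with $|\xi|\leq R+1$. A shortest lattice path from $0$ to $\xi$ has at most $2|\xi|/\sqrt3$ steps, and we follow it along bonds starting from $x$. After $k$ steps the error is at most $Cks$ in direction and $Ck^2s$ in position. Thus there is an atom within $CR^2s$ of $x+e^{i\theta}\xi$. Every point of $B_R(x)$ is within $1/\sqrt3+CR^2s<1-\alpha$ of one of these atoms, so $B_R(x)$ contains no other atom.
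\end{proof}

\section{Zero-Order Limit}

The contribution of $V_1$ to the energy of an atom contains terms which are linear in the strain, and these cannot be bounded by $e_0$. As in \cite[Section 4]{SS}, we add and subtract the linearization and arrange the result in non-negative terms.

\begin{proposition}\label{prop:rewrite}
There are site energies $e_n(x)=e_n(x,X)$ and radii $r_n$, $n\geq0$, with $e_0$ as in \eqref{def:e0}, such that the following holds. Each $e_n$ is invariant under isometries, depends only on $X\cap B_{r_n}(x)$, and satisfies
\begin{equation}\label{ineq:en}
\tfrac{19}{20}\,e_0(x)\leq e_n(x)\leq C_n\dev_{r_n}(x)^2.
\end{equation}
Let $E_n(X;A)=\sum_{x\in X\cap A}e_n(x)$ and $E_n(X)=E_n(X;\R^2)$. Then
\begin{align}
|E_n(X;A)-E_l(X;A)|&\leq C\alpha2^{-l}E_0(X;A+B_{r_n})&&\text{for }l\leq n,\label{ineq:loc}\\
|E(X)-E_n(X)|&\leq C\alpha2^{-n}E_0(X)&&\text{for finite }X.\label{ineq:glob}
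\end{align}
\end{proposition}

\begin{proof}
\textbf{Splitting the tail.} Let $(\chi_k)_{k\geq1}$ be a smooth dyadic partition of unity on $[0,\infty)$, with $\chi_1$ supported in $[0,4]$ and $\chi_k$ supported in $[2^{k-1},2^{k+1}]$ for $k\geq2$. Fix a smooth $U_*$, supported in $[0,3/2]$, with $6U_*'(1)=1$. Put
\[
p_k=\sum_{\xi\neq0}|\xi|(\chi_kV_1)'(|\xi|),\qquad U_k=\chi_kV_1-p_kU_* .
\]
By [V3] we have $\sum_kp_k=0$, and so $\sum_kU_k=V_1$. Fix $k$ and let $R=2^{k+1}$. Then $U=U_k$ vanishes beyond $R$, and
\begin{equation}\label{eq:U}
\omega:=\|U\|_{C^2}\leq C\alpha R^{-13},\qquad\sum_{\xi\neq0}|\xi|U'(|\xi|)=0.
\end{equation}

\textbf{The tangent.} Let $\Lambda$ be the hexagon of lattice points at graph distance at most $2R$ from $0$. For $v:\Lambda\to\R^2$ and a unit edge $b=\{\xi,\xi'\}$ of $\Lambda$, set
\[
\gamma_b(v)=(\xi-\xi')\cdot(v(\xi)-v(\xi')),\qquad\ell(v)=\frac12\sum_{\xi\neq0}U'(|\xi|)\frac{\xi}{|\xi|}\cdot(v(\xi)-v(0)).
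\]
Suppose that $|\gamma_b(v)|\leq1$ for all $b$. Then the affine interpolant of $v$ has symmetric gradient $O(1)$ on every lattice triangle, and the skew parts on adjacent triangles differ by $O(1)$. Hence $v$ is within $CR^2$ of an infinitesimal rigid motion. Since $\ell$ vanishes on such motions, $|\ell(v)|\leq C\omega R^4$. By the Hahn--Banach theorem there are coefficients $c_b$ with
\[
\ell=\sum_bc_b\gamma_b,\qquad\sum_b|c_b|\leq C\omega R^4.
\]
By averaging, we make them invariant under the symmetries of $\Lambda$. Testing with $v(\xi)=\xi$ and using \eqref{eq:U} gives $\sum_bc_b=0$. By symmetry,
\begin{equation}\label{eq:tele}
\sum_{b\text{ parallel to }b_0}c_b=0\qquad\text{for every edge }b_0.
\end{equation}

\textbf{Telescoping.} If $\dev_{3R}(x)<1/100$, the atoms which can be reached from $x$ in at most $2R$ steps along close pairs form a graph isomorphic to $\Lambda$, with $x$ corresponding to $0$. The isomorphism is unique up to a symmetry of $\Lambda$. It therefore assigns a well-defined coefficient $c(x,b)$ to each close pair $b$ of this graph. In all other cases put $c(x,b)=0$. Define
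\begin{align*}
g_k(x)={}&\frac12\sum_{y\neq x}U(|x-y|)-\frac12\sum_{\xi\neq0}U(|\xi|)-\sum_bc(x,b)(|b|-1)\\
&+\frac12\sum_{b\ni x}(|b|-1)\sum_{x'\in X}c(x',b).
\end{align*}
The last two terms cancel when summed over a finite configuration.

Let $D=\dev_{8R}(x)$, and suppose first that $D<10^{-3}$. Then $\dev_{3R}(x')<1/100$ for all atoms $x'\in B_{3R}(x)$, and their labellings can be chosen as translates of each other. The last term of $g_k(x)$ thus vanishes by \eqref{eq:tele}. Write the atoms near $x$ as $x+e^{i\theta}(\xi+v(\xi))$, where $\max|v|$ is as close to $D$ as we wish, or smaller. The part of the first three terms which is linear in $v$ is $\ell(v)-\sum_bc_b\gamma_b(v)=0$. Taylor's formula gives $|g_k(x)|\leq C\omega R^4D^2$. If $D\geq10^{-3}$, we use the bound $|g_k(x)|\leq C\omega R^6$, which always holds. In both cases Lemma~\ref{lem:rigid} and \eqref{eq:U} yield
\[
|g_k(x)|\leq C\omega R^6D^2\leq\delta_kE_0(X;B_{20R}(x)),\qquad\delta_k:=C\alpha R^{-3}.
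\]

\textbf{Conclusion.} Set
\[
\tilde g_k(x)=g_k(x)+\delta_k\sum_{y\in X\cap B_{20R}(x)}\big(e_0(y)-e_0(x)\big),\qquad e_n=e_0+\sum_{k=1}^n\tilde g_k .
\]
The added term also sums to zero over a finite $X$, so that $E_n(X)\to E(X)$ as $n\to\infty$. A disc of radius $20R$ contains at most $CR^2$ atoms. Hence
\[
-C\alpha2^{-k}e_0(x)\leq\tilde g_k(x)\leq2\delta_kE_0(X;B_{20R}(x)),
\]
which gives \eqref{ineq:loc}, \eqref{ineq:glob} and the lower bound in \eqref{ineq:en}, with $r_n=21\cdot2^{n+1}$. For the upper bound note that, by [V2], $e_0(y)\leq C_0\dev_2(y)^2\leq C_n\dev_{r_n}(x)^2$ for all atoms $y$ which occur.
\end{proof}

\begin{remark}\label{rem:zero}
By \eqref{ineq:glob}, $(1-C\alpha)E_0\leq E\leq(1+C\alpha)E_0$. Testing with $N$ lattice points nearest to the origin gives $0\leq m(N)\leq C\sqrt N$. This is the estimate of \cite{Th06} for our class of potentials. It says nothing about the shape, which is selected at the next order.
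\end{remark}

\section{First order $\Gamma$-Limit}

We now study $\eps E$ as $\eps\to0$, using the non-negative measures
\[
\mu_{n,j}=\eps_j\sum_{x\in X_j}e_n(x,X_j)\,\delta_{\eps_jx}.
\]
We refer to \cite{AFP} for functions of bounded variation. If $u$ is such a function with values in $S^1\cup\{0\}$, then $\Omega=\{u\neq0\}$ has finite perimeter. We denote by $\Omega^1$ its points of density one, by $\partial^*\Omega$ its reduced boundary, by $\nu$ the outer normal, and by $e^{6i\theta}$ the inner trace of $u$. Distances and derivatives on $S^1$ refer to arc length. Every function $F$ on $S^1$ is extended by $F(0)=0$.

\subsection{The interior of the cluster}

The orientations of adjacent triangles differ by an amount which is linear in the strain, whereas the energy controls only its square. The next lemma shows that the linear part telescopes.

\begin{lemma}\label{lem:div}
Let $F\in C^2(S^1)$. To every triangle $T$ with $s_T\leq C\alpha$ one can assign a matrix $f_T\in\R^{2\times2}$ with $|f_T|\leq C\|F\|_{C^2}s_T$ such that the following holds. If $T$ and $T'$ lie on opposite sides of a common side with unit normal $\nu$, then
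\[
\big|(F(u_{T'})-F(u_T))\nu-(f_{T'}-f_T)\nu\big|\leq C\|F\|_{C^2}(s_T^2+s_{T'}^2).
\]
\end{lemma}

\begin{proof}
Put $\Phi(\theta)=F(e^{6i\theta})$, and let $f_T$ be the real linear map
\[
f_Tz=-i\Phi'(\theta_T)(a_Tz-\beta_T\bar z).
\]
We choose the affine maps of $T$ and $T'$ so that they agree on the common side. Evaluating \eqref{def:chart} at $z=i\nu$, we see that $e^{a-i\theta}(1-\beta\bar\nu^2)$ takes the same value for both triangles. Write $[\,\cdot\,]$ for differences and $s=s_T+s_{T'}$. Taking logarithms, and adjusting $\theta_{T'}$ by a multiple of $2\pi$, we get $[a-i\theta-\beta\bar\nu^2]=O(s^2)$. That is,
\[
[\theta]\nu=-i[a\nu-\beta\bar\nu]+O(s^2).
\]
In particular $[\theta]=O(s)$. Hence, up to errors $C\|F\|_{C^2}s^2$, we have $[\Phi(\theta)]=\Phi'(\theta_T)[\theta]$ and $[f]\nu=-i\Phi'(\theta_T)[a\nu-\beta\bar\nu]$.
\end{proof}

\begin{proposition}\label{prop:compact}
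Let $A\subset\R^2$ be open, let $\sup_j\mu_{0,j}(A)<\infty$, and let $\mu_{0,j}\to\mu_0$ weakly$^*$ in $A$. Then a subsequence of $(u_j)$ converges in $L^1_{\rm loc}(A)$ to some $u\in BV_{\rm loc}(A;S^1\cup\{0\})$. Moreover,
\begin{equation}\label{ineq:price}
|DF(u)|\leq\tfrac94\,\mu_0\qquad\text{for all }F:S^1\to[-\tfrac12,\tfrac12]\text{ with }\operatorname{Lip}F\leq10^3.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Compactness.} Let $F\in C^2(S^1)$. Define $f_j=f_T$ on $\eps_jT$ for $T\in\T(X_j)$, and $f_j=0$ elsewhere. By Lemma~\ref{lem:tri}~(i), $f_j\to0$ in $L^2_{\rm loc}(A)$. The distribution $DF(u_j)-\dv f_j$ is a measure on the rescaled sides. On sides which are not free, its density is estimated by Lemma~\ref{lem:div}. On free sides, the density is at most $\|F\|_\infty+C\alpha\|F\|_{C^2}$. We assign half of each free side to either endpoint and apply Lemma~\ref{lem:tri}~(i), (ii). This gives, for compact $K\subset A$,
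\begin{equation}\label{ineq:meas}
|DF(u_j)-\dv f_j|(K)\leq\big(4\|F\|_\infty+C\alpha\|F\|_{C^2}\big)\,\mu_{0,j}(K+B_{2\eps_j}).
\end{equation}
Let $B\subset\subset A$ be a disc. Bounded sets of measures are precompact in $W^{-1,3/2}(B)$. Taking for $F$ the real and the imaginary part, we see that $(Du_j)$ is precompact in that space. Ne\v cas' inequality \cite{Ne} states that $\|v-\bar v\|_{L^{3/2}(B)}\leq C_B\|Dv\|_{W^{-1,3/2}(B)}$, where $\bar v$ is the mean of $v$. So $(u_j)$ is precompact in $L^1_{\rm loc}(A)$. By \eqref{ineq:meas}, a limit $u$ belongs to $BV_{\rm loc}$ and satisfies
\begin{equation}\label{ineq:C2}
|DF(u)|\leq\big(4\|F\|_\infty+C\alpha\|F\|_{C^2}\big)\mu_0 .
\end{equation}

\textbf{Lipschitz functions.} Consider the functions $G$ with $|G|\leq\frac12$ and $\|G\|_{C^2}\leq C_*$, and let $\mathcal G$ be a countable $C^1$-dense subset of them. If the universal constant $C_*$ is large enough, every $F\in C^1$ as in \eqref{ineq:price} satisfies
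\[
|F'|\leq\sup_{G\in\mathcal G}|G'|\ \text{ on }S^1,\qquad|F(z)-F(z')|\leq\sup_{G\in\mathcal G}|G(z)-G(z')|\ \text{ for }z,z'\in S^1\cup\{0\}.
\]
For small $\alpha_0$, \eqref{ineq:C2} gives $|DG(u)|\leq\frac94\mu_0$ for all $G\in\mathcal G$. The diffuse part $D^du$ of $Du$ is concentrated where the approximate limit $\tilde u$ lies in $S^1$, and it is tangent to $S^1$. Hence the chain rule \cite[Theorem 3.96]{AFP} reads
\[
|DG(u)|=|G'(\tilde u)|\,|D^du|+|G(u^+)-G(u^-)|\,\Ha\res J_u .
\]
Taking the supremum of the densities over $\mathcal G$ proves \eqref{ineq:price} for $F\in C^1$. The general case follows by mollifying $F$.
\end{proof}

\subsection{The free surface}

For $\nu\in S^1$, let $Q_\nu$ be the open unit square centred at $0$ with two sides orthogonal to $\nu$. We define the boundary layer energies
\begin{equation}\label{def:phi}
\varphi_n(\nu)=\inf\Big\{\liminf_{j\to\infty}\mu_{n,j}(Q_\nu):\ \eps_j\to0,\ u_j\to1_{\{y\cdot\nu<0\}}\text{ in }L^1(Q_\nu)\Big\},
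\end{equation}
where the infimum runs over all sequences $(\eps_j)$ and all configurations $X_j$. By rescaling $\eps_j$, the same infimum for the square $tQ_\nu$ equals $t\varphi_n(\nu)$.

\begin{lemma}\label{lem:phi}
The functions $\varphi_n$ are lower semicontinuous and converge uniformly to a function $\varphi$, which we call the surface tension. It is invariant under the point group of $\Lat$ and satisfies $1/5\leq\varphi\leq C$ and $\varphi(i)\leq1+C\alpha$.
\end{lemma}

\begin{proof}
If $\nu_k\to\nu$ and $t<1$, then $tQ_\nu\subset Q_{\nu_k}$ for large $k$. A diagonal sequence gives $t\varphi_n(\nu)\leq\liminf_k\varphi_n(\nu_k)$, and semicontinuity follows. The half lattice $\{\xi\in\Lat:\xi\cdot\nu\leq0\}$ shows that $\varphi_0\leq C$. For $\nu=i$ each atom of its top row lacks two bonds, so $\varphi_0(i)\leq1$. Applying \eqref{ineq:loc} and \eqref{ineq:en} on $tQ_\nu$ and letting $t\to1$, we find that $\varphi_n$ and $\varphi_l$, $l\leq n$, agree up to a factor $1+C\alpha2^{-l}$. This gives the convergence and the upper bounds. The choice $F\equiv\frac12$ on $S^1$ in \eqref{ineq:price} yields $\varphi_n\geq\frac{19}{20}\cdot\frac29>\frac15$. The symmetry is inherited from $e_n$.
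\end{proof}

A competitor in \eqref{def:phi} may contain many dislocations, and it need not be close to any one translate of $\Lat$. Nevertheless it can be attached to a perfect crystal at little cost.

\begin{lemma}\label{lem:glue}
Fix $n$, $\nu$ and $\tau\in(0,\frac14)$. There are arbitrarily large $L$ with the following property. For every translate $Y$ of $\Lat$ there is a configuration $Z$ which coincides with $Y$ in $\{x\cdot\nu\leq-\tau L\}$, has no atom in $\{x\cdot\nu\geq\tau L\}$, and satisfies
\[
E_n(Z;LQ_\nu)\leq(\varphi_n(\nu)+\tau)L.
\]
\end{lemma}

\begin{proof}
Take a sequence in \eqref{def:phi} with $\mu_{n,j}(Q_\nu)\leq\varphi_n(\nu)+\tau/2$, and write $X=X_j$, $L=1/\eps_j$. Let $K$ be a large number, fixed while $j\to\infty$.

\textbf{The upper half.} The upper half of $LQ_\nu$ contains $O(L)$ irregular atoms. It contains $o(L^2)$ regular ones, because $u_j\to0$ there. Hence there is a line $\{x\cdot\nu=t'\}$ with $t'\in(0,\tau L)$ whose $r_n$-neighbourhood contains $o(L)$ atoms of $X\cap LQ_\nu$. We delete all atoms above it. This raises the energy in $LQ_\nu$ by $o(L)$.

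\textbf{The lower half.} By averaging, there is $t\in(-\frac34\tau L,-\frac12\tau L)$ such that the $5K^2$-neighbourhood $\Sigma'$ of the strip $\Sigma=\{t<x\cdot\nu<t+K\}$ satisfies
\begin{equation}\label{eq:strip}
E_0(X;\Sigma'\cap LQ_\nu)+\int_{\Sigma'\cap LQ_\nu}|u_X-1|\,dx=o(L).
\end{equation}
Cut $\Sigma$ into blocks of length $K^2$. Call a block with centre $z$ \emph{good} if $B_{5K^2}(z)\subset LQ_\nu$ and
\[
d_{B_{K^2}(z)}(X,Y+v)\leq1/K\qquad\text{for some }|v|\leq1.
\]
This does not depend on $Y$. By Lemma~\ref{lem:rigid}, the displayed condition holds as soon as $E_0(X;B_{5K^2}(z))+\int_{B_1(z)}|u_X-1|\,dx$ is below a positive threshold depending only on $K$. By \eqref{eq:strip}, only $o(L)$ of the blocks meeting $LQ_\nu$ are not good.

We keep $X$ above $\Sigma$ and use $Y$ below $\Sigma$. In a good block we use those of the following points $p(y)$, $y\in Y$, which lie in the block. If $y\cdot\nu\geq t+2K/3$, then $p(y)$ is the atom of $X$ within $1/K$ of $y+v$. Otherwise
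\[
p(y)=y+\max\{0,3(y\cdot\nu-t)/K-1\}\,v .
\]
These points agree with $X$ near the top of the block and with $Y$ near its bottom. On every disc of radius $r_n+1$ meeting the block, they are within $C_n/K$ of a translate of $\Lat$. Finally, we delete all atoms within distance $1$ of a short side of a block, or of a block which is not good. For large $K$ the result $Z$ is a configuration.

By \eqref{ineq:en}, the $O(KL)$ atoms of $Z\cap LQ_\nu$ within distance $r_n+1$ of $\Sigma$ have energy at most $C_nK^{-2}$ each, unless they are within $r_n$ of the region just cleared. There are at most $C_nL/K+o(L)$ such exceptions, each of energy at most $C_n$. The atoms further below have energy zero. Altogether
\[
E_n(Z;LQ_\nu)\leq E_n(X;LQ_\nu)+C_nL/K+o(L),
\]
uniformly in $Y$. We choose first $K$ and then $j$ large.
\end{proof}

\begin{theorem}\label{th:gamma}
Let $\eps_j\to0$.\\
(i) Let $X_j$ be finite configurations with $\sup_j\eps_jE(X_j)<\infty$. Suppose that $u_j\to u$ in $L^1_{\rm loc}(\R^2)$ and that $\mu_{n,j}\to\mu_n$ weakly$^*$ for all $n$. Then
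\begin{equation}\label{ineq:liminf}
\liminf_{j\to\infty}\eps_jE(X_j)\geq\liminf_{n\to\infty}\mu_n(\R^2)\geq\int_{\partial^*\Omega}\varphi(e^{-i\theta}\nu)\,d\Ha+\frac{19}{20}\,\mu_0(\Omega^1).
\end{equation}
(ii) For every bounded convex polygon $P$ there are configurations $X_j$, with all $\eps_jX_j$ in a fixed bounded set, such that $u_j\to1_P$ in $L^1(\R^2)$ and $\eps_jE(X_j)\to\int_{\partial P}\varphi(\nu)\,d\Ha$.
\end{theorem}

\begin{proof}
\textbf{Liminf inequality.} The first inequality follows from \eqref{ineq:glob}. By \eqref{ineq:en} we have $\mu_n(\Omega^1)\geq\frac{19}{20}\mu_0(\Omega^1)$. Since $\Omega^1$ and $\partial^*\Omega$ are disjoint, it remains to bound from below the density $\psi$ of $\mu_n$ with respect to $\Ha\res\partial^*\Omega$. We use the blow-up method of \cite{FM92}.

At $\Ha$-almost every $y\in\partial^*\Omega$ we have $r^{-1}\mu_n(y+r\overline{Q_\nu})\to\psi(y)$ as $r\to0$, and the functions $u(y+r\,\cdot)$ converge to $e^{6i\theta}1_{\{z\cdot\nu<0\}}$ in $L^1(Q_\nu)$. Take $r_k\to0$. Choose $j=j(k)$ so large that $\eps_j/r_k\leq1/k$,
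\[
\mu_{n,j}(y+r_kQ_\nu)\leq\mu_n(y+r_k\overline{Q_\nu})+r_k/k,\qquad\|u_j-u\|_{L^1(y+r_kQ_\nu)}\leq r_k^2/k.
\]
Then the configurations $e^{-i\theta}(X_j-y/\eps_j)$, with the parameters $\eps_j/r_k$, are admissible in \eqref{def:phi} for the normal $e^{-i\theta}\nu$. Hence $\psi(y)\geq\varphi_n(e^{-i\theta}\nu)$. We integrate and let $n\to\infty$.

\textbf{Limsup inequality.} Fix $n$ and $\tau$, and start from $\Lat\cap\eps_j^{-1}P$. For each side of $P$, take $L\geq1/\tau$ from Lemma~\ref{lem:glue}. We cover the corresponding side of $\eps_j^{-1}P$ by a row of adjacent squares $z_k+LQ_\nu$ centred on it. Near the corners we leave out pieces of length independent of $j$, so that each row is far from the other sides and rows. In the central rectangle $\{|(x-z_k)\cdot\nu|<\tau L\}$ of each square, we replace the atoms by those of $z_k+Z$, where $Z$ belongs to $Y=\Lat-z_k$. The two sets agree above and below the rectangle. After deleting all atoms within distance $1$ of the lateral sides of the rectangles, we obtain a configuration $X_j$.

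Each square contributes at most $(\varphi_n(\nu)+\tau)L+C_n(\tau L+1)$ to $E_n(X_j)$. The corners contribute a bounded amount, and the remaining atoms contribute nothing. Thus $u_j\to1_P$, and by \eqref{ineq:glob}
\[
\limsup_{j\to\infty}\eps_jE(X_j)\leq(1+C2^{-n})\int_{\partial P}\big(\varphi_n(\nu)+C_n\tau\big)\,d\Ha.
\]
We let $\tau\to0$, then $n\to\infty$, and take a diagonal sequence. The matching lower bound is (i).
\end{proof}

\begin{remark}
Thus the $\Gamma$-limit of $\eps E$ at a single crystal $1_P$ is $\int_{\partial P}\varphi\,d\Ha$. Taking thin rectangles for $P$ shows that $\varphi$ depends only on $V$, and not on the choices made in Section~3.
\end{remark}

\section{Minimum Problems}

The Wulff shape of $\varphi$ and its support function are
\[
W=\{x\in\R^2:x\cdot\nu\leq\varphi(\nu)\text{ for all }\nu\in S^1\},\qquad h(\nu)=\max_{x\in W}x\cdot\nu\leq\varphi(\nu).
\]
By Lemma~\ref{lem:phi}, $W$ is a convex body which is invariant under rotation by $\pi/3$. Its inradius $r_W=\min_{S^1}h$ lies in $[\frac15,\frac{21}{20}]$. We recall Wulff's theorem \cite{FM91}: every set $A$ of finite perimeter and finite positive area satisfies
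\begin{equation}\label{ineq:wulff}
\int_{\partial^*A}h(\nu)\,d\Ha\geq2\sqrt{|W||A|},
\end{equation}
with equality only if $A$ is a translate of a dilate of $W$, up to a null set.

A polycrystal can have less surface energy than the right-hand side of \eqref{ineq:wulff}. The next proposition shows that the price \eqref{ineq:price} outweighs this gain.

\begin{proposition}\label{prop:wulff}
Let $u\in BV(\R^2;S^1\cup\{0\})$ with $|\Omega|>0$. Let $M\geq0$ be such that
\begin{equation}\label{ass:M}
r_W|DF(u)|(\Omega^1)\leq\tfrac52M\qquad\text{for all }F:S^1\to[0,1]\text{ with }\operatorname{Lip}F\leq10^3,
\end{equation}
and put $S=\int_{\partial^*\Omega}h(e^{-i\theta}\nu)\,d\Ha$. Then
\[
S+M\geq2\sqrt{|W||\Omega|}.
\]
If equality holds, then $M=0$, $u$ equals a constant $e^{6i\theta}$ on $\Omega$, and $\Omega$ is a translate of a dilate of $e^{i\theta}W$.
\end{proposition}

\begin{proof}
By scaling we may assume $r_W=1$ and $|\Omega|=1$. By symmetry, $W$ lies between the unit disc and a circumscribed regular hexagon. With $w=2\sqrt{|W|}$ and $w_0=2\sqrt\pi$, we therefore have
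\[
1\leq h\leq1.155\ \text{ on }S^1,\qquad w\leq1.051\,w_0<3.73.
\]
Assume that $S+M\leq w$. We have to show that equality holds and that $u$ and $M$ are as stated.

The perimeter of $\Omega$ satisfies $w_0\leq\operatorname{Per}\Omega\leq S\leq w-M$. For $A\subset\Omega$ of finite perimeter, let $b(A)=\Ha(\partial^*A\cap\Omega^1)$. Adding the Euclidean isoperimetric inequalities for $A$ and $\Omega\setminus A$ gives
\begin{equation}\label{ineq:rel}
w_0\big(\sqrt{|A|}+\sqrt{1-|A|}\big)\leq\operatorname{Per}\Omega+2b(A)\leq w-M+2b(A).
\end{equation}
We call $|\{u\in K\}|$ the mass of a set $K\subset S^1$, and we put $\delta=10^{-3}$.

\textbf{Step 1: one orientation dominates.} We claim that two closed sets $K_0,K_1\subset S^1$ at distance at least $\delta$ cannot both have mass at least $0.1$. Otherwise, apply \eqref{ass:M} and the coarea formula to $\min\{1,\dist(\cdot,K_0)/\delta\}$. This gives a set $A$ with $0.1\leq|A|\leq0.9$ and $b(A)\leq\frac52M$. Since $M\leq w-w_0$, \eqref{ineq:rel} leads to the contradiction
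\[
1.264\,w_0\leq w+4M\leq5w-4w_0\leq1.255\,w_0 .
\]

Suppose that all closed arcs of length $\delta$ have mass less than $0.1$. Joining such arcs, we find a closed arc with mass in $[0.1,0.2)$. The points at distance at least $\delta$ from it have mass greater than $0.6$, contrary to the claim. So some closed arc of length $\delta$ has mass at least $0.1$. By the claim, the concentric closed arc $I$ of length $3\delta$ has mass greater than $0.9$.

Choose a point of $I$ such that the parts of $I$ strictly on either side of it have mass at most $\frac12$. After a rotation this point is $1$. We write the points of $S^1$ as $e^{i\vartheta}$ with $\vartheta\in(-\pi,\pi]$. Then $\{|\vartheta|>3\delta\}$ has mass less than $0.1$, and each of the arcs $K^\pm=\{0\leq\pm\vartheta\leq3\delta\}$ has mass at least $0.4$.

\textbf{Step 2: small misorientations.} Let $F=\min\{1,2|\vartheta|\}$, and define
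\[
a=\int_{\partial^*\Omega}F(e^{6i\theta})\,d\Ha,\qquad b=|DF(u)|(\Omega^1),\qquad\tau_*=\inf\{\tau>0:|\{F(u)>\tau\}|\leq0.1\}.
\]
Then $|DF(u)|(\R^2)=a+b$, $\ b\leq\frac52M$ and $\tau_*\leq6\delta$. We show that
\begin{equation}\label{ineq:tau}
\tau_*\leq60\,\delta M.
\end{equation}
Let $0<\tau<\tau_*$. One of the sets $\{\pm\vartheta>\tau/2\}$ has mass greater than $0.05$, say the one with the plus sign. Put $G=\min\{3\delta,\dist(\cdot,K^-)\}$. For $0<s<\tau/2$, the set $A_s=\{G(u)>s\}$ has area in $[0.05,0.6]$. By \eqref{ineq:rel}, $2b(A_s)\geq(1.198-1.051)w_0>\frac12$. The coarea formula and \eqref{ass:M}, applied to $G/(3\delta)$, give
\[
\tau/8\leq|DG(u)|(\Omega^1)\leq3\delta\cdot\tfrac52M,
\]
which proves \eqref{ineq:tau}.

For $\tau>\tau_*$, the area $t$ of $\{F(u)>\tau\}$ is at most $0.1$. Hence
\[
wt\leq1.051\sqrt{0.1}\;w_0\sqrt t\leq\tfrac13\operatorname{Per}\{F(u)>\tau\}.
\]
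Integrating over $\tau\in(0,1)$ and using \eqref{ineq:tau}, we obtain
\begin{equation}\label{ineq:poinc}
w\int_\Omega F(u)\,dy\leq w\tau_*+\tfrac13(a+b)\leq0.224\,M+\tfrac13(a+b).
\end{equation}

\textbf{Step 3: comparison with a single crystal.} Let $v=(1-\frac14F(u))1_\Omega$. Its level sets have area at most one. So the coarea formula and \eqref{ineq:wulff} give
\[
\int h\Big(\frac{Dv}{|Dv|}\Big)\,d|Dv|\geq w\int_0^1|\{v>s\}|^{1/2}\,ds\geq w\int v\,dy=w-\frac w4\int_\Omega F(u)\,dy.
\]
On $\partial^*\Omega$ we may take $\theta=\vartheta/6$. Since $h$ has Lipschitz constant at most $1.155$,
\[
h(\nu)-h(e^{-i\theta}\nu)\leq\min\{0.155,\ 1.155\,|\vartheta|/6\}\leq0.155\,F .
\]
As $h\geq1$, it follows that $(1-\frac14F)h(\nu)\leq h(e^{-i\theta}\nu)-0.095\,F$. Therefore
\[
\int h\Big(\frac{Dv}{|Dv|}\Big)\,d|Dv|\leq S-0.095\,a+\frac{1.155}4\,b .
\]
We combine the two bounds with \eqref{ineq:poinc} and $b\leq\frac52M$, and arrive at
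\[
w\leq S-0.095\,a+\frac{1.155}4\,b+\frac{a+b}{12}+0.056\,M\leq S-0.01\,a+0.99\,M.
\]
Since $S+M\leq w$, we conclude that $M=a=0$ and $S=w$. Then also $b=0$, so $F(u)$ vanishes and $u=1_\Omega$. The equality case of \eqref{ineq:wulff} identifies $\Omega$.
\end{proof}

We can now prove the main result. Let $W_*=(\varrho|W|)^{-1/2}W$ and $\sigma=2\sqrt{|W|/\varrho}$.

\begin{theorem}\label{th:main}
There is a universal $\alpha_0>0$ such that the following holds whenever $V$ satisfies {\rm[V1]--[V3]} with $\alpha\leq\alpha_0$. As $N\to\infty$,
\begin{equation}\label{eq:main}
\inf_{(\R^2)^N}H=e_\infty N+\sigma\sqrt N+o(\sqrt N).
\end{equation}
Let $X_N$ be minimizers or, more generally, configurations of $N$ atoms with $H(X_N)\leq\inf H+o(\sqrt N)$. Then, after a suitable rigid motion of each $X_N$,
\[
u_{X_N}(\sqrt N\,\cdot)\to1_{W_*}\ \text{ in }L^1(\R^2),\qquad\frac1N\sum_{x\in X_N}\delta_{x/\sqrt N}\to\varrho\,1_{W_*}\,dy\ \text{ weakly}.
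\]
Moreover, for every compact subset $K$ of the interior of $W_*$, the number of irregular atoms in $\sqrt NK$ is $o(\sqrt N)$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:sep}, \eqref{eq:main} means that $m(N)/\sqrt N\to\sigma$.

\textbf{Upper bound.} Countably many of the half planes defining $W$ suffice to define it. Thus $W$ is the decreasing limit of bounded polygons $W_k$ whose sides lie on lines $\{x\cdot\nu=\varphi(\nu)\}$. By the divergence theorem, $\int_{\partial W_k}\varphi\,d\Ha=2|W_k|$. Let $\tau\in(0,1)$, and apply Theorem~\ref{th:gamma}~(ii) with $\eps=N^{-1/2}$ to the dilate of $W_k$ of area $(1-\tau)/\varrho$. By Lemma~\ref{lem:tri}~(iii), the resulting configurations have $(1-\tau+o(1))N$ atoms. We add the missing atoms far away, as in Remark~\ref{rem:zero}. Hence
\[
\limsup_{N\to\infty}m(N)/\sqrt N\leq2\sqrt{|W_k|/\varrho}+C\sqrt\tau .
\]
The right-hand side tends to $\sigma$ as $k\to\infty$ and $\tau\to0$.

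\textbf{Lower bound.} Let $\sigma_-=\liminf_Nm(N)/\sqrt N\in[0,\sigma]$. Consider configurations $X_j$ with $N_j\to\infty$ atoms and $\eps_jE(X_j)\to\sigma_-$, where $\eps_j=N_j^{-1/2}$. By Lemma~\ref{lem:tri}, the sets $\Omega_j=\{u_j\neq0\}$ have bounded perimeters and $|\Omega_j|\to1/\varrho$. Summing the Sobolev inequality over the squares $Q$ of the unit grid gives
\[
|\Omega_j|\leq C\max_Q|\Omega_j\cap Q|^{1/2}\big(\operatorname{Per}\Omega_j+|\Omega_j|\big).
\]
So some square carries an area bounded away from zero. After translations and along a subsequence, Proposition~\ref{prop:compact} therefore yields $u_j\to u$ in $L^1_{\rm loc}$ with $t:=\varrho|\Omega|\in(0,1]$ and $u\in BV(\R^2)$. We may also assume that $\mu_{n,j}\to\mu_n$ for all $n$.

Fix $n$ and $R>1$. By averaging and Lemma~\ref{lem:tri}~(iii), there are $R_j\in(R,R+1)$ such that at most $\eps_j^{-1}(C_n|\Omega\setminus B_{R-1}|+o(1))$ atoms lie within $r_n$ of $\partial B_{R_j/\eps_j}$. The configuration $X_j'=X_j\setminus B_{R_j/\eps_j}$ has at least $(1-t-o(1))N_j$ atoms, and
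\[
\eps_jE_n(X_j)\geq\mu_{n,j}(B_R)+\eps_jE_n(X_j')-C_n|\Omega\setminus B_{R-1}|-o(1).
\]
We use \eqref{ineq:glob} and \eqref{ineq:en} for both $X_j$ and $X_j'$, together with $E(X_j')\geq m(\#X_j')$. Letting $j$, $R$ and $n$ tend to infinity in this order, we deduce from \eqref{ineq:liminf} and $h\leq\varphi$ that
\[
\sigma_-\geq S+M+\sigma_-\sqrt{1-t},\qquad M:=\tfrac{19}{20}\mu_0(\Omega^1),
\]
with $S$ as in Proposition~\ref{prop:wulff}. To verify \eqref{ass:M}, apply \eqref{ineq:price} to the function $F-\frac12$ on $S^1$. It suffices to note that $|D1_\Omega|(\Omega^1)=0$ and $\frac{21}{20}\cdot\frac94\cdot\frac{20}{19}<\frac52$. Thus $S+M\geq\sigma\sqrt t$, and
\[
\sigma_-\geq\sigma\sqrt t+\sigma_-\sqrt{1-t}.
\]
Since $t>0$ and $\sigma\geq\sigma_-$, $\sigma>0$, this forces $t=1$ and $\sigma_-=\sigma=S+M$. This proves \eqref{eq:main}.

\textbf{Convergence.} The preceding argument now applies to every subsequence of $(X_N)$. It gives a further subsequence for which equality holds in Proposition~\ref{prop:wulff}. So, up to a rigid motion, $u=1_{W_*}$ and $\mu_0(\Omega^1)=0$. Since $|\Omega_j|\to|\Omega|$, the convergence $u_j\to u$ holds in $L^1(\R^2)$. Consequently the infimum of $\|u_{X_N}(\sqrt N\,\cdot)-1_{W_*}\|_{L^1}$ over all rigid motions of $X_N$ tends to zero along the whole sequence, and we choose the motions accordingly. The empirical measures converge by Lemma~\ref{lem:tri}~(iii). The last assertion follows from \eqref{ineq:e0}, because every limit $\mu_0$ vanishes on $K$.
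\end{proof}

Next we relate $W$ to the shape found in \cite{AFS} for sticky discs. Let $W_{\rm hex}$ be the regular hexagon with vertices $\frac2{\sqrt3}e^{ik\pi/3}$, and let $h_{\rm hex}$ be its support function. The use of Euler's formula below follows \cite{DF,DNP}.

\begin{proposition}\label{prop:hex}
For every $\tau>0$ and all sufficiently small $\alpha$, we have $(1-\tau)W_{\rm hex}\subset W\subset(1+\tau)W_{\rm hex}$. In particular, $\sigma\to\sqrt{12}$ as $\alpha\to0$.
\end{proposition}

\begin{proof}
The second inclusion follows from Lemma~\ref{lem:phi}. For the first, let $X_j$ be given by Theorem~\ref{th:gamma}~(ii) for a rectangle $P$. Consider the planar graph of bonds of $X_j$. Let $k_D$ be the number of sides of a face $D$, counted with multiplicity. Euler's formula and \eqref{ineq:e0} give
\[
\sum_D(k_D-3)\leq3\#X_j-\#\{\text{bonds}\}\leq E_0(X_j).
\]
Put the mass $\eps_j(1-3/k_D)$ on the rescaled midpoint of each side of each face $D$. Along a subsequence these measures converge to some $\tilde\mu$, and $\mu_{0,j}\to\mu_0$. Both limits have total mass at most $(1+C\alpha)\int_{\partial P}\varphi\,d\Ha$.

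Fix a small $\eta>0$, and call a face large if $k_D>3/\eta$. For large $j$ this includes the unbounded face. Take a smooth $F:S^1\to[1,2/\sqrt3]$ with $F(1)=2/\sqrt3$ and $F=1$ outside the $\eta$-neighbourhood of $1$. Let $v_j$ be equal to $F(u_T)$ on the rescaled triangular faces $\eps_jT$, to $0$ on the large faces, and to $1$ on the others. The last ones have total area $O(\eps_j)$, and the triangular faces differ from $\T(X_j)$ only next to irregular atoms. So $v_j\to\frac2{\sqrt3}1_P$ in $L^1$.

Let $\xi\in\Lat$ be a unit vector, and consider the density $|[v_j]\,\xi\cdot\nu|$ of $\partial_\xi v_j$ on a bond. Between a triangle and a face which is neither triangular nor large, it is at most $2/\sqrt3-1<\frac14\leq1-3/k_D$. On a side of a large face it is at most $1+C\eta+C\alpha$, because $F(u_T)>1$ implies $|\xi\cdot\nu|\leq\sqrt3/2+C\eta+C\alpha$ on the sides of $T$. We treat the bonds between two triangles by Lemma~\ref{lem:div}, subtracting a divergence as in \eqref{ineq:meas}. In the limit, with $C(\eta)$ depending only on $\eta$,
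\[
\tfrac2{\sqrt3}|\xi\cdot\nu|\,\Ha\res\partial P\leq(1+C\eta+C(\eta)\alpha)\tilde\mu+C(\eta)\alpha\,\mu_0 .
\]
Choosing the best $\xi$ on each side of $P$, we get
\[
\int_{\partial P}h_{\rm hex}\,d\Ha\leq(1+C\eta+C(\eta)\alpha)\int_{\partial P}\varphi\,d\Ha.
\]
Both integrands are even and bounded. Letting $P$ degenerate to a segment thus gives the same inequality pointwise, and we choose first $\eta$ and then $\alpha$ small.
\end{proof}

It remains to check the hypotheses for the potentials named in the introduction.

\begin{proposition}\label{prop:lj}
Let $0<\alpha\leq\alpha_0$. For all sufficiently large $p$, both potentials in \eqref{def:lj} satisfy {\rm[V1]--[V3]} after a change of the units of length and energy.
\end{proposition}

\begin{proof}
For large $q$, let $z(r)=r^{-q}$ or $z(r)=e^{-q(r-1)}$, respectively. Then $z$ is convex and decreasing, with $z(1)=1$ and $z'(1)=-q$. Put
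\[
b=\frac{\sum_{\xi\neq0}|\xi|\,z'(|\xi|)\,z(|\xi|)}{\sum_{\xi\neq0}|\xi|\,z'(|\xi|)},\qquad V=\frac{z^2-2bz}{2b-1}.
\]
Then $b<1$, and $1-b$ is exponentially small in $q$. Up to units, $V$ is the Lennard-Jones potential with $p=q$, or the Morse potential with $p=q-\log b$. Since $b$ is continuous in $q$, all large $p$ occur. By construction,
\[
V(1)=-1,\qquad\sum_{\xi\neq0}|\xi|V'(|\xi|)=0,\qquad V'(1)=-\frac{2q(1-b)}{2b-1}\to0\ \text{ as }q\to\infty.
\]
Hypothesis [V1] holds for large $q$, because $z(1-\alpha)\to\infty$.

Let $\zeta$ be smooth with $0\leq\zeta\leq1$, $\zeta=1$ on $[0,1+\alpha/2]$ and $\zeta=0$ on $[1+\alpha,\infty)$. Define
\[
V_0=\zeta\,\big(V-V'(1)(r-1)\big),\qquad V_1=(1-\zeta)V+\zeta V'(1)(r-1).
\]
As $q\to\infty$, the functions $r^{16}V_1$, $r^{16}V_1'$ and $r^{16}V_1''$ tend to zero uniformly on $[1-\alpha,\infty)$. Moreover $\sum_{\xi\neq0}|\xi|V_0'(|\xi|)=6V_0'(1)=0$. This gives [V3].

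The upper bound in [V2] holds since $V_0$ is smooth with $V_0(1)=-1$ and $V_0'(1)=0$. For the lower bound, the convexity of $z$ yields
\[
V+1-V'(1)(r-1)=\frac{(z-1)^2+2(1-b)\big(z-1+q(r-1)\big)}{2b-1}\geq(z-1)^2 .
\]
It also yields $|z-1|\geq|r-1|/(2\alpha)$ for $|r-1|\leq\alpha$, as soon as $z(1+\alpha)\leq\frac12$. Hence $V_0+1\geq\zeta(z-1)^2+1-\zeta\geq\alpha^{-1}(r-1)^2$ on this interval.
\end{proof}

\end{document}
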